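\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rek}[thm]{Remark}

\newcommand{\sym}{\mathrm{sym}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\phi\times\sym^2f}
\numberwithin{equation}{section}

\begin{document}

\title[Quantum fluctuations on the modular surface]{The Non-Vanishing and Distribution of Quantum Fluctuations on the Modular Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ run over the Hecke--Maass cusp forms, or the holomorphic Hecke cusp forms, for the full modular group, and let $\mu_f$ be the mass of $f$. The mean square of the matrix elements $\mu_f(\psi)$ is known. It does not decide whether a positive proportion of them are non-zero, or whether some rescaling of them has a limit law. Assuming GRH, we answer both questions when $\psi$ is a finite linear combination of Hecke--Maass cusp forms. For a fixed even Hecke--Maass cusp form $\phi$, at least $1/12$ of the values $L(1/2,\pf)$ are non-zero. We bound the distribution of $\log|\mu_f(\psi)|$ from below by $1/12$ of a maximum of Gaussians, and deduce that no affine normalization of $\mu_f(\psi)$ has a non-degenerate limit. When each form is weighted by its share of the variance, $|\mu_f(\phi)|$ is asymptotically log-normal. The main tool is a twisted $1$-level density for the family $\{\pf\}$ with support in $(-3/4,3/4)$. The Ramanujan conjecture is not assumed.
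\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a quantized chaotic system, the diagonal matrix elements of an observable are expected to fluctuate about the classical average like a Gaussian, with a variance dictated by the classical flow \cite{FP,EFK}. Arithmetic systems are among the few for which this can be tested rigorously. They need not be generic, as Kurlberg and Rudnick \cite{KR} found for cat maps.

Let $f$ be a Hecke cusp form for $\mathrm{SL}(2,\Z)$: either a Maass form of eigenvalue $\frac14+t_f^2$ and weight $k=0$, or a holomorphic form of weight $k=2t_f+1$. Let $\mu_f$ be the probability measure on the modular surface proportional to $y^{k-2}|f|^2\,dx\,dy$. These measures equidistribute as $t_f\to\infty$ \cite{Li,So,HS}. The fluctuations of an observable $\psi$ of mean zero are
\[
\xi_f(\psi)\ =\ \sqrt{t_f}\int\psi\,d\mu_f .
\]
Their variance was computed by Luo and Sarnak \cite{LS} for holomorphic forms, and by Zhao \cite{Zh} and Sarnak and Zhao \cite{SZ} for Maass forms. If $\phi$ is an even Hecke--Maass cusp form, the variance of $\xi_f(\phi)$ is a positive multiple of $L(\frac12,\phi)$.

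By Watson's formula \cite{Wa}, $\xi_f(\phi)^2$ is essentially the central value $L(\frac12,\pf)$. The conjectures of Keating and Snaith \cite{KeSn} therefore suggest that $|\xi_f(\phi)|$ is log-normal. The conflict with the physical prediction is studied in Chapter 3 of Siu's thesis \cite{Si}. Central values can be bounded from above in distribution by general methods \cite{Ho,RS1}, but such bounds leave open two possibilities. Almost all the fluctuations might vanish, or they might be Gaussian on a smaller scale. Among the roughly $T^2$ forms with $t_f\asymp T$, the variance and the Lindel\"of hypothesis produce only $T^{2-\eps}$ non-zero fluctuations. We rule out both possibilities under the Generalized Riemann Hypothesis (GRH).

Fix one of the two types of forms. Let $\F(T)$ be the set of those with $T<t_f\le 2T$, and let $\PP_T$ be the uniform probability measure on $\F(T)$. Write $\LL=\log\log T$, and let $\Phi$ be the standard normal distribution function. Our main results are as follows.

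\begin{thm}\label{thm:nonvan}
Assume GRH, and let $\phi$ be a fixed even Hecke--Maass cusp form. Then
\[
\liminf_{T\to\infty}\ \PP_T\big(L(\tfrac12,\pf)\ne0\big)\ \ge\ \frac1{12}.
\]
If $L(\frac12,\phi)\neq0$, the same bound holds for the proportion of $f$ with $\xi_f(\phi)\ne0$.
\end{thm}

If $\phi$ is odd, or if $L(\frac12,\phi)=0$, then $\xi_f(\phi)=0$ for all $f$. Among finite linear combinations it thus suffices to consider
\begin{equation}\label{eq:psi}
\psi\ =\ c_1\phi_1+\dots+c_m\phi_m ,
\end{equation}
where $m\ge1$, the $c_i$ are non-zero reals, and the $\phi_i$ are orthonormal, real-valued, even Hecke--Maass cusp forms with $L(\frac12,\phi_i)\ne0$.

\begin{thm}\label{thm:dist}
Assume GRH, let $\psi$ be as in \eqref{eq:psi}, and put
\[
Z_f\ =\ \frac{\log|\xi_f(\psi)|+\frac14\LL}{\frac12\sqrt\LL}\ \in\ [-\infty,\infty).
\]
For all real $a<b$,
\begin{align}
\liminf_{T\to\infty}\PP_T(a<Z_f<b)&\ \ge\ \frac1{12}\big(\Phi(b)^m-\Phi(a)^m\big),\label{eq:lower}\\
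\limsup_{T\to\infty}\PP_T(Z_f>a)&\ \le\ 1-\Phi(a)^m.\label{eq:upper}
\end{align}
\end{thm}

\begin{cor}\label{cor:noclt}
Assume GRH, let $\psi$ be as in \eqref{eq:psi}, and let $A_T>0$ and $B_T\in\R$ be arbitrary. If $A_T(\xi_f(\psi)-B_T)$ converges in law along a sequence $T\to\infty$, then the limit is a point mass.
\end{cor}

We can also say exactly which forms produce the variance. The factor $L(1,\sym^2f)$ below is the weight used in \cite{LS,SZ}.

\begin{thm}\label{thm:weighted}
Assume GRH, and let $\phi$ be an even Hecke--Maass cusp form with $L(\frac12,\phi)\ne0$. Give $f\in\F(T)$ probability proportional to $L(1,\sym^2f)|\xi_f(\phi)|^2$. Then, as $T\to\infty$,
\[
\frac{\log|\xi_f(\phi)|-\frac14\LL}{\frac12\sqrt\LL}
\]
converges in law to a standard Gaussian.
\end{thm}

Thus a positive proportion of the fluctuations have size $(\log T)^{-1/4+o(1)}$, while the variance comes from rare forms whose fluctuations have size $(\log T)^{1/4+o(1)}$.

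The proofs use the zeros near the central point. Due\~nez and Miller \cite{DM} showed that, for holomorphic $f$ of a single weight, the low lying zeros of $\{\pf\}$ agree with $\mathrm{SO(even)}$; their $1$-level density has support $(-\frac5{24},\frac5{24})$. For an $\mathrm{SO(even)}$ family, the $1$-level density yields non-vanishing only once the support exceeds $\frac23$. We reach $\frac34$ for both types of forms, treating the Kloosterman sums as Iwaniec, Luo and Sarnak \cite{ILS} did for $\{\sym^2f\}$, and we do so in the presence of a short Dirichlet polynomial.

The passage from such a twisted density to a lower bound in distribution is due to Radziwi\l\l\ and Soundararajan \cite{RS2}. The new half of Theorem \ref{thm:dist} is \eqref{eq:lower}; the bound \eqref{eq:upper} is of a known type, and is included because Corollary \ref{cor:noclt} needs it. Weighted limit theorems like Theorem \ref{thm:weighted} were proved for other families in \cite{Fa,BELP}.

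By GRH we mean the Riemann Hypothesis for $L(s,\sym^2f)$, for $L(s,\pf)$, and for the Dirichlet twists $L(s,\phi\otimes\chi)$. It is assumed from now on. In \S\ref{sec:prelim} we collect summation formulas and set up three random models. In \S\ref{sec:family} we compute the twisted $1$-level density and the twisted first moment. The theorems are deduced in \S\ref{sec:fluct}, and \S\ref{sec:concl} records what remains open. The Bessel transforms are evaluated in Appendix \ref{sec:app}. Implied constants may depend on $\eps$, on the observables and on fixed test functions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cusp Forms}

Let $\lambda_f(n)$ and $\lambda_\phi(n)$ be the Hecke eigenvalues of $f$ and $\phi$, with Satake parameters $\alpha_p^{\pm1}$ and $\beta_p^{\pm1}$. The eigenvalues are real, and
\begin{equation}\label{eq:hecke}
\lambda_f(m)\lambda_f(n)\ =\ \sum_{d\mid(m,n)}\lambda_f(mn/d^2).
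\end{equation}
All Satake parameters are at most $p^{7/64}$ in modulus \cite[Appendix 2]{Ki}. Hence
\begin{equation}\label{eq:vp}
v_p\ :=\ \frac{\lambda_\phi(p)}{\sqrt p}\ \ll\ p^{-25/64},\qquad\text{and}\qquad \sum_p|v_p|^3<\infty .
\end{equation}
For even $\phi$, Watson's formula \cite[Theorem 3]{Wa} and Stirling's formula give
\begin{equation}\label{eq:watson}
|\xi_f(\phi)|^2\ =\ (C_\phi+o(1))\,\frac{L(\frac12,\phi)\,L(\frac12,\pf)}{L(1,\sym^2f)^2}\qquad(t_f\to\infty),
\end{equation}
where $C_\phi>0$ depends only on $\phi$ and on the type of $f$. Under GRH both central values are non-negative.

\subsection{Summation Formulas}

For $h\in C_c^\infty(0,\infty)$ put
\[
\langle Y\rangle_h\ =\ \frac1{T^2}\sum_f h\Big(\frac{t_f}T\Big)\frac{Y(f)}{L(1,\sym^2f)},\qquad I(h)\ =\ \frac1{\pi^2}\int_0^\infty uh(u)\,du .
\]
Let $\tau_t(n)=\sum_{ab=n}(a/b)^{it}$. For holomorphic forms put $\mathcal E_h=0$, and for Maass forms put
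\[
\mathcal E_h(\ell,n)\ =\ \frac1{\pi T^2}\int_0^\infty h\Big(\frac tT\Big)\frac{\tau_t(\ell^2)\tau_t(n^2)}{|\zeta(1+2it)|^2}\,dt .
\]
The following consequence of the Petersson and Kuznetsov formulas is proved in Appendix \ref{sec:app}.

\begin{lem}\label{lem:trace}
There are Schwartz functions $H_\pm$, independent of $T$, such that for $\ell n\le T^4$
\begin{multline}\label{eq:trace}
\langle\lambda_f(\ell^2)\lambda_f(n^2)\rangle_h\ =\ I(h)\delta_{\ell,n}-\mathcal E_h(\ell,n)\\
+\sum_\pm\sum_{c\ge1}\frac{S(\ell^2,n^2;c)\,e(\pm2\ell n/c)}{\sqrt{c\ell n}}H_\pm\Big(\frac{cT^2}{\ell n}\Big)+O\Big(\frac{\ell n\log T}{T^5}\Big).
\end{multline}
For $h$ supported in a fixed compact set, the implied constant and each Schwartz seminorm of $H_\pm$ are bounded by a constant times some $C^j$-norm of $h$.
\end{lem}

Only $c\le \ell nT^{-2+\eps}$ matter in \eqref{eq:trace}, and $1/\zeta(1+2it)\ll\log T$ for $t\asymp T$. Weil's bound $S(a,b;c)\ll(a,b,c)^{1/2}c^{1/2+\eps}$ therefore gives
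\begin{equation}\label{eq:orth}
\langle\lambda_f(\ell^2)\lambda_f(n^2)\rangle_h\ =\ I(h)\delta_{\ell,n}+O(\ell^2T^{-1/2+\eps})\qquad(\ell\le T^{1/10},\ n\le T^3).
\end{equation}

For the fixed form $\phi$ we use the classical bounds (see \cite[Chapter 8]{Iw})
\begin{equation}\label{eq:wilton}
\sum_{n\le z}\lambda_\phi(n)^2\ll z,\qquad \sum_{n\le z}\lambda_\phi(n)e(\theta n)\ll z^{1/2+\eps}\quad\text{uniformly in }\theta\in\R .
\end{equation}
The prime number theorem for Rankin--Selberg $L$-functions \cite{LY}, with prime powers removed by \eqref{eq:vp}, gives
\begin{equation}\label{eq:mertens}
\sum_{p\le z}\frac{\lambda_{\phi_i}(p)\lambda_{\phi_j}(p)\log p}{p}\ =\ \delta_{i,j}\log z+O(1).
\end{equation}
Finally, for every character $\chi$ modulo $c$ and every real $t$, GRH gives
\begin{equation}\label{eq:grh}
\sum_{p\le z}\lambda_\phi(p)\chi(p)p^{it}\log p\ \ll\ z^{1/2}\big(cz(1+|t|)\big)^\eps .
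\end{equation}
Here the squares of primes are removed by \eqref{eq:wilton}, and the higher powers contribute $O(z^{1/3+7/64+\eps})$.

\subsection{Three Averages and Their Models}

Fix a non-zero $h\ge0$. Let $\A_0$, $\A_1$ and $\A_\phi$ denote the averages over $f$, normalized to have total mass one, with respective weights
\[
\frac{h(t_f/T)}{L(1,\sym^2f)},\qquad h(t_f/T),\qquad \frac{h(t_f/T)\,L(\frac12,\pf)}{L(1,\sym^2f)} .
\]
We use the same symbols for the corresponding probabilities.

Let $X(n)$ be the multiplicative function with $X(p^a)=\sin((a+1)\theta_p)/\sin\theta_p$. It satisfies \eqref{eq:hecke}. We consider three laws under which the angles $\theta_p\in[0,\pi]$ are independent. Under $\E_0$ they have the Sato--Tate distribution, so the $X(n)$ are orthonormal. Under $\E_1$ and $\E_\phi$, the density of $\theta_p$ with respect to Sato--Tate measure is $\sum_{a\ge0}M_*(p^a)X(p^{2a})$, where
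\[
M_1(\ell)=\frac1\ell,\qquad M_\phi(\ell)=\sum_{dn=\ell}\frac{\mu^2(d)\lambda_\phi(n)}{d\sqrt n}.
\]
Both densities are positive (see \S\ref{sec:def}), and $\E_*X(\ell^2)=M_*(\ell)$. Under each of the three laws,
\begin{equation}\label{eq:local}
\E X(p^2),\ \E X(p^4)\ \ll\ p^{-25/64},\qquad \operatorname{Var}X(p^2)=1+O(p^{-25/64}).
\end{equation}

A finite sum $Q=\sum_\ell q(\ell)\lambda_f(\ell^2)$ becomes a random variable on replacing $\lambda_f$ by $X$. We call $Q$ \emph{short} if it is supported on $\ell\le T^{o(1)}$ and $\sum|q(\ell)|\le T^{o(1)}$. By \eqref{eq:hecke}, a product of boundedly many short sums is short. Put
\[
x=T^{1/\log\LL},\qquad y=T^{1/\LL^2},\qquad P_\phi=\sum_{p\le y}v_p\lambda_f(p^2).
\]

\begin{lem}\label{lem:gauss}
Under $\E_1$, the moments of $\mathbf P=(P_{\phi_1},\dots,P_{\phi_m})/\sqrt\LL$ tend to those of the standard Gaussian measure $\gamma_m$ on $\R^m$. Under $\E_\phi$, the moments of $(P_\phi-\LL)/\sqrt\LL$ tend to those of $\gamma_1$. Also $\E_0\,e^{\theta P_\phi}\ll e^{\theta^2\LL/2}$ for real $|\theta|\le2$.
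\end{lem}

\begin{proof}
The terms are independent and $|X(p^2)|\le3$, so by \eqref{eq:vp} each joint cumulant of order at least three is $O(1)$. By \eqref{eq:mertens} and \eqref{eq:local} the covariances are $\delta_{i,j}\log\log y+O(1)$, and $\log\log y=\LL-2\log\LL$. The mean is $O(1)$ under $\E_1$. It is $\log\log y+O(1)$ under $\E_\phi$, since $M_\phi(p)=v_p+1/p$. The last claim follows from $\E_0e^{\theta v_pX(p^2)}=1+\theta^2v_p^2/2+O(|v_p|^3)$.
\end{proof}

\section{The Family $\{\pf\}$}\label{sec:family}

Throughout this section $\phi$ is any fixed even Hecke--Maass cusp form.

\subsection{Definition, Gamma Factors, Functional Equation}\label{sec:def}

The function $L(s,\pf)$ is a Rankin--Selberg convolution of cusp forms on $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$, and so is entire. Its Satake parameters are $\alpha_p^{j}\beta_p^{\pm1}$ with $j=0,\pm2$. Its gamma factor is
\[
L_\infty(s,t_f)=\prod_{\kappa}\prod_\pm\Gamma_\R(s+\kappa\pm it_\phi),\qquad \Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2),
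\]
where $\kappa$ runs over $1,2t_f,2t_f+1$ for holomorphic $f$, and over $0,\pm2it_f$ for Maass $f$. The functional equation has sign $+1$. For holomorphic $f$ this is computed in \cite[Appendix A]{DM}. For Maass $f$ it holds because $\phi$ and $\sym^2f$ are unramified at every place. Consequently the zeros $\frac12+i\gamma$ are symmetric about $\frac12$, and the order of vanishing at $\frac12$ is even.

\subsubsection{The Dirichlet series}

Let $\Delta(u)=(1-\alpha_p^2u)(1-\alpha_p^{-2}u)$. Then $\sum_a\lambda_f(p^{2a})u^a=(1+u)/\Delta(u)$. With $s_a=(u^{a+1}-w^{a+1})/(u-w)$, it follows that
\begin{align}
\sum_{a\ge0}\lambda_f(p^{2a})(s_a+uw\,s_{a-1})
&=\frac{(1+u)(1+w)}{u-w}\Big(\frac u{\Delta(u)}-\frac w{\Delta(w)}\Big)\notag\\
&=\frac{(1+u)(1+w)(1-uw)}{\Delta(u)\Delta(w)} .\label{eq:localid}
\end{align}
Taking $u=\beta_pp^{-s}$ and $w=\beta_p^{-1}p^{-s}$, and multiplying over $p$, we obtain
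\begin{equation}\label{eq:series}
L(s,\pf)\ =\ L(2s,\sym^2\phi)\sum_{d,n\ge1}\frac{\mu^2(d)\lambda_\phi(n)\lambda_f(d^2n^2)}{(d^2n)^s}.
\end{equation}

Now set $\alpha_p=e^{i\theta_p}$. The local density of $\E_1$ is $(1+p^{-1})/\Delta(p^{-1})>0$. That of $\E_\phi$ is \eqref{eq:localid} at $s=\frac12$. It is positive, because $u$ and $w$ then lie in the open unit disc and are either real or complex conjugate.

\subsubsection{Sums over prime powers}

Write $-\frac{L'}L(s,\pf)=\sum\Lambda(n)a(n)n^{-s}$. As in \cite[\S3.1]{DM},
\begin{equation}\label{eq:apnu}
a(p^\nu)\ =\ (\beta_p^\nu+\beta_p^{-\nu})\big(\lambda_f(p^{2\nu})-\lambda_f(p^{2\nu-2})+1\big).
\end{equation}
In particular $a(p)=\lambda_\phi(p)\lambda_f(p^2)$. For a finitely supported real sequence $b$, put
\[
W(b)\ =\ \sum_{n\ge2}\frac{\Lambda(n)a(n)b(n)}{\sqrt n\,\log n}.
\]

\begin{lem}\label{lem:powers}
Suppose $|b(n)|\le B\log n$ for $n\ge2$. Under each of the three laws,
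\[
W(b)\ =\ \sum_pv_p\,b(p)X(p^2)+\sum_p\frac{(\lambda_\phi(p)^2-2)\,b(p^2)}{2p}+O_{L^2}(B).
\]
\end{lem}

\begin{proof}
In the model the second factor in \eqref{eq:apnu} is at most $3$ in modulus. The terms with $\nu\ge3$ are thus $\ll B\sum_p\sum_{\nu\ge3}p^{-25\nu/64}\log p\ll B$. What is left of the terms with $\nu=2$ is a sum of the independent variables $X(p^4)-X(p^2)$, with coefficients $O(Bp^{-50/64}\log p)$. By \eqref{eq:local} it has mean $O(B)$ and variance $O(B^2)$.
\end{proof}

\subsubsection{Explicit formula}

Let $g$ be real and even, with $g(u)\ll(1+u^2)^{-1}$. Suppose that $\widehat g(v)=\int g(u)e(-uv)\,du$ is Lipschitz and supported in $[-\sigma,\sigma]$. For $3\le R\le T^4$, the explicit formula \cite[\S5.5]{IK} reads
\begin{equation}\label{eq:explicit}
\sum_\gamma g\Big(\frac{\gamma\log R}{2\pi}\Big)\ =\ \frac{\log T^4}{\log R}\,\widehat g(0)-W(b_{g,R})+O\Big(\frac1{\log R}\Big),
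\end{equation}
where $b_{g,R}(n)=2\frac{\log n}{\log R}\,\widehat g\big(\frac{\log n}{\log R}\big)$. We have used Stirling's formula in the form
\[
2\operatorname{Re}\frac{L_\infty'}{L_\infty}(\tfrac12+ir,t_f)=\log T^4+O(\log(2+|r|))\qquad(t_f\asymp T).
\]

\subsection{Twisted $1$-Level Density}

Fix $\sigma<\frac34$, take $R=T^4$, and abbreviate $W=W(b_{g,R})$. Let $D(f)$ be the left side of \eqref{eq:explicit}.

\begin{lem}\label{lem:primes}
Let $\delta=\frac12\min(3-4\sigma,\frac18)$. For $\ell\le T^{1/10}$,
\[
\langle\lambda_f(\ell^2)W\rangle_h\ =\ I(h)\,\E_0\big(X(\ell^2)W\big)+O(\ell^2T^{-\delta}).
\]
\end{lem}

To prove this, we insert \eqref{eq:apnu} and apply \eqref{eq:trace} to each term. The diagonal terms give exactly the stated main term. It remains to bound the others.

\subsubsection{Contribution from $\nu=1$}

By \eqref{eq:wilton}, the error term in \eqref{eq:trace} contributes
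\[
\ll\ \ell T^{-5+\eps}\sum_{p\le T^3}|\lambda_\phi(p)|\sqrt p\ \ll\ \ell T^{-1/2+\eps}.
\]
Since $\tau_t(p^2)=1+p^{2it}+p^{-2it}$, estimate \eqref{eq:grh} shows that $\mathcal E_h$ contributes $O(T^{-1+\eps})$.

For the Kloosterman terms, restrict to $N<p\le2N$, where $N\le T^{4\sigma}$. We may assume $c\le C=\ell NT^{-2+\eps}$. Then $c<p$, so $(p,c)=1$. On $(\Z/c\Z)^\times$, the function
\[
K(n)\ =\ S(\ell^2,n^2;c)\,e(\pm2\ell n/c)
\]
is $O(c^{1/2+\eps})$ by Weil's bound. Expand it as $K=\sum_{\chi\bmod c}k_\chi\,\chi$. Parseval and Cauchy--Schwarz give $\sum_\chi|k_\chi|\ll c^{1+\eps}$.

The remaining weight $p^{-1}\widehat g(\log p/\log R)H_\pm(cT^2/\ell p)$ has size and total variation $O(1/N)$ on $(N,2N]$. Applying \eqref{eq:grh} to each $\chi$, we find that this range of primes contributes
\begin{equation}\label{eq:limit}
\ll\ T^\eps\sum_{c\le C}\frac{c}{\sqrt{c\ell N}}\ \ll\ \frac{T^\eps C^{3/2}}{\sqrt{\ell N}}\ \ll\ \ell NT^{-3+3\eps}\ \le\ \ell T^{4\sigma-3+3\eps}.
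\end{equation}

\subsubsection{Contribution from $\nu\ge2$}

Here we apply \eqref{eq:orth} with $n=p^\nu$, $p^{\nu-1}$ and $1$. The total error is
\[
\ll\ \ell^2T^{-1/2+\eps}\sum_{\nu\ge2}\ \sum_{p^\nu\le T^3}p^{-25\nu/64}\ \ll\ \ell^2T^{-11/64+\eps}.
\]
This completes the proof of Lemma \ref{lem:primes}. \qed

\subsubsection{Removing the harmonic weights}

Let $\eta=\delta/10$. Fix a smooth function $V$ on $[0,\infty)$ which equals $1$ on $[0,\frac12]$ and vanishes beyond $1$, and put
\[
\omega\ =\ \sum_n\frac{\lambda_f(n^2)}nV\Big(\frac n{T^\eta}\Big).
\]
We have $\sum\lambda_f(n^2)n^{-s}=L(s,\sym^2f)/\zeta(2s)$. Under GRH this is $O((T|s|)^\eps)$ for $\operatorname{Re}s\ge\frac34$, by the Borel--Carath\'eodory and three circles theorems. Mellin inversion then gives
\[
L(1,\sym^2f)\ =\ \zeta(2)\,\omega+O(T^{-\eta/5}).
\]
In the model, $\omega$ is within $O(T^{-\eta/2})$ of $\sum X(n^2)/n$ in $L^2(\E_0)$. The latter sum is the density of $\E_1$ with respect to $\E_0$.

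Let $Q$ be short. We record three bounds.
\begin{itemize}
\item In the family, $\langle|Q|^2\rangle_h\le T^{o(1)}$ by \eqref{eq:orth}. Also $W\ll\log T$, by \eqref{eq:explicit} and the usual count of zeros in unit intervals.
\item In the model, $|Q|\le T^{o(1)}$. Also $\E_0W^2\ll1$, by Lemma \ref{lem:powers} and \eqref{eq:mertens}.
\item The product $\omega Q$ is supported on $\ell\le T^{2\eta}$, and the absolute values of its coefficients sum to at most $T^{o(1)}$.
\end{itemize}
Apply \eqref{eq:orth} and Lemma \ref{lem:primes} to $\omega Q$. For some $\delta'>0$, we get
\begin{equation}\label{eq:count}
\sum_fh(t_f/T)=\zeta(2)I(h)T^2+O(T^{2-\delta'})
\end{equation}
and
\begin{equation}\label{eq:natural}
\A_1(Q)=\E_1(Q)+O(T^{-\delta'}),\qquad \A_1(QW)=\E_1(QW)+O(T^{-\delta'}).
\end{equation}

\subsubsection{Summary}

\begin{prop}\label{prop:density}
Let $\sigma<\frac34$. For every fixed polynomial $q$ in $m$ variables,
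\[
\lim_{T\to\infty}\A_1\big(q(\mathbf P)\,D\big)\ =\ \Big(\widehat g(0)+\frac{g(0)}2\Big)\int q\,d\gamma_m .
\]
\end{prop}

\begin{proof}
By \eqref{eq:explicit} and \eqref{eq:natural} we may work in the model $\E_1$, where $Q=q(\mathbf P)$ is bounded in $L^2$. Apply Lemma \ref{lem:powers} to $W$, with $B\ll1/\log R$. By \eqref{eq:mertens}, the second sum in that lemma is
\[
\sum_p\frac{(\lambda_\phi(p)^2-2)\,2\log p}{p\log R}\,\widehat g\Big(\frac{2\log p}{\log R}\Big)\ =\ -\frac{g(0)}2+o(1).
\]
In the first sum, the primes $p\le y$ contribute $O(\log y/\log R)=o(1)$ in $L^2$. The contribution of the primes $p>y$ is independent of $Q$ and has mean $o(1)$. Thus $\E_1(QW)=-\frac12g(0)\E_1Q+o(1)$, and Lemma \ref{lem:gauss} finishes the proof.
\end{proof}

\begin{rek}
For $q=1$ this is the $\mathrm{SO(even)}$ density. The restriction $\sigma<\frac34$ comes from \eqref{eq:limit}, where we use no cancellation between different characters or moduli.
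\end{rek}

\subsection{Twisted First Moment}

For holomorphic $f$, the case $\ell=1$ of the next lemma goes back to \cite{LS}.

\begin{lem}\label{lem:first}
There is an absolute $\eta>0$ such that, for $\ell\le T^\eta$,
\[
\langle\lambda_f(\ell^2)L(\tfrac12,\pf)\rangle_h\ =\ 2I(h)L(1,\sym^2\phi)M_\phi(\ell)+O(T^{-1/3}).
\]
\end{lem}

\begin{proof}
Put $h_z(u)=h(u)T^{-2z}L_\infty(\frac12+z,uT)/L_\infty(\frac12,uT)$. By Stirling's formula, on any strip $-\frac14\le\operatorname{Re}z\le A$, each $C^j$-norm of $h_z$ is $\ll e^{O(|z|)}$, uniformly in $T$. The functional equation shows that the left side of the lemma equals
\[
\frac1{\pi i}\int_{(2)}\langle\lambda_f(\ell^2)L(\tfrac12+z,\pf)\rangle_{h_z}\,T^{2z}e^{z^2}\frac{dz}z .
\]
Insert \eqref{eq:series}, and let $j$ index the Dirichlet series of $L(2s,\sym^2\phi)$. The terms with $j^2d^2n>T^{2+\eta}$ are negligible, as one sees by moving the contour far to the right. For the other terms, move it to $\operatorname{Re}z=\eta$ and apply \eqref{eq:trace} to $\lambda_f(\ell^2)\lambda_f((dn)^2)$. There are four contributions.

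The error term in \eqref{eq:trace} contributes $O(T^{-2+O(\eta)})$, by \eqref{eq:wilton}.

The Kloosterman terms are negligible unless $c\le\ell dnT^{-2+\eta}$. This forces $j,d,c\le T^{3\eta}$ and $n\ge T^{2-5\eta}$. As a function of $n$, the factor $S(\ell^2,d^2n^2;c)e(\pm2\ell dn/c)$ is periodic modulo $c$ and bounded by $c$. Expand it in additive characters and sum over $n$, using \eqref{eq:wilton} and partial summation. The total is $O(T^{-1+O(\eta)})$.

In the term $\mathcal E_{h_z}$ we undo the truncation. By \eqref{eq:localid}, the Dirichlet series becomes
\[
L(\tfrac12+z,\phi)L(\tfrac12+z+2it,\phi)L(\tfrac12+z-2it,\phi).
\]
Under GRH this is $O((T(1+|z|))^\eps)$ on $\operatorname{Re}z=\eta$. The contribution is thus $O(T^{-1+O(\eta)})$.

After undoing the truncation, the diagonal is
\[
\frac1{\pi i}\int_{(2)}I(h_z)L(1+2z,\sym^2\phi)\sum_{dn=\ell}\frac{\mu^2(d)\lambda_\phi(n)}{(d^2n)^{1/2+z}}\,T^{2z}e^{z^2}\frac{dz}z .
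\]
Move the contour to $\operatorname{Re}z=-\frac14$. The only pole is at $z=0$, and it gives the main term. The new integral is $O(T^{-1/2+\eps})$.
\end{proof}

Combining \eqref{eq:orth}, \eqref{eq:natural} and Lemma \ref{lem:first}, we have shown the following.

\begin{prop}\label{prop:transfer}
For every short $Q$ and each $*\in\{0,1,\phi\}$, we have $\A_*(Q)=\E_*(Q)+o(1)$.
\end{prop}

\section{The Fluctuations $\xi_f(\psi)$}\label{sec:fluct}

It suffices to prove the theorems for the smooth averages $\A_1$ and $\A_\phi$. Indeed, by \eqref{eq:count} and Lemma \ref{lem:first}, their unnormalized masses are asymptotically proportional to $I(h)T^2$. We may therefore approximate the indicator function of $(1,2]$ from above and below.

\subsection{The Logarithm of the Central Value}

For fixed $0<\kappa<1$, let $\G_\phi$ be the set of $f$ such that $L(s,\pf)$ has no zero $\frac12+i\gamma$ with $|\gamma|\log T^4\le2\pi\kappa$. The next lemma follows the approach of \cite{RS2}. We estimate the prime powers in mean square, which avoids the Ramanujan conjecture.

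\begin{lem}\label{lem:log}
There is a function $r(f)\ge0$, with $\A_1(r^2)+\A_\phi(r^2)\ll(\log\LL)^2$, such that
\begin{align}
|\log L(1,\sym^2f)|&\ \le\ r&&\text{for all }f,\label{eq:logone}\\
\log L(\tfrac12,\pf)&\ \le\ P_\phi-\tfrac12\LL+r&&\text{for all }f,\label{eq:logup}\\
\log L(\tfrac12,\pf)&\ \ge\ P_\phi-\tfrac12\LL-O_\kappa(r\log\LL)&&\text{for }f\in\G_\phi.\label{eq:loglow}
\end{align}
\end{lem}

\begin{proof}
Write $L(s)=L(s,\pf)$. For \eqref{eq:logup} and \eqref{eq:loglow} we may assume $L(\frac12)\ne0$. For real $s\ge\frac12$, integrating $-\frac{L'}L(s+z)x^zz^{-2}$ along a vertical line and moving it to the left gives
\begin{equation}\label{eq:selberg}
\sum_{n\le x}\frac{\Lambda(n)a(n)}{n^s}\log\frac xn\ =\ -\frac{L'}L(s)\log x-\Big(\frac{L'}L\Big)'(s)-\sum_\rho\frac{x^{\rho-s}}{(\rho-s)^2},
\end{equation}
where $\rho$ runs over all zeros. Integrate over $s\ge\frac12$, divide by $\log x$, and take real parts. The trivial zeros lie in $\operatorname{Re}s\le0$ and contribute $O(1)$. The functional equation gives $\frac{L'}L(\frac12)\ll\log T$. With $b(n)=\max(1-\log n/\log x,0)$, we obtain
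\begin{equation}\label{eq:logL}
\log L(\tfrac12)\ =\ W(b)+\sum_\gamma J(\gamma\log x)+O(\log\LL),
\end{equation}
where
\[
J(\tau)\ =\ \operatorname{Re}\int_0^\infty\frac{e^{i\tau-u}}{(u-i\tau)^2}\,du\ =\ -\int_{|\tau|}^\infty\frac{\sin u}{u^2}\,du .
\]
From the last expression, $-C\log(1+\tau^{-2})\le J(\tau)\le C(1+\tau^2)^{-1}$ for an absolute constant $C$.

Put $U=\sum_\gamma(1+\gamma^2\log^2x)^{-1}$. The sum over zeros in \eqref{eq:logL} is always at most $CU$. If $f\in\G_\phi$, then $|\gamma|\log x\gg\kappa/\log\LL$ for every zero, so that sum is at least $-O_\kappa(U\log\LL)$.

It remains to bound $W(b)-P_\phi+\frac12\LL$ and $U$ in mean square. The first is short, so by Proposition \ref{prop:transfer} we may use the model and Lemma \ref{lem:powers}. By \eqref{eq:mertens}, the second sum in that lemma is $-\frac12\LL+O(\log\LL)$. The first sum, minus $P_\phi$, has mean and variance
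\[
\ll\ 1+\sum_{p\le y}v_p^2\frac{\log p}{\log x}+\sum_{y<p\le x}v_p^2\ \ll\ \log\LL
\]
under both $\E_1$ and $\E_\phi$.

To bound $U$, let $g_0(u)=\sum_\pm\big(\sin\pi(u\pm\frac14)\big)^2/\big(\pi(u\pm\frac14)\big)^2$. Then $g_0(u)\asymp(1+u^2)^{-1}$, and $\widehat g_0$ is Lipschitz and supported in $[-1,1]$. Formula \eqref{eq:explicit} with $R=x$ gives $U\ll\log\LL+|W(b_{g_0,x})|$. The sum $W(b_{g_0,x})$ is short, and has bounded mean square by Lemma \ref{lem:powers} and \eqref{eq:mertens}.

Finally, apply \eqref{eq:selberg} to $L(s,\sym^2f)$ and integrate over $s\ge1$. Under GRH its logarithmic derivative at $1$ is $O(\log T)$, and the zeros contribute $O(x^{-1/2}\log T)$. Hence $\log L(1,\sym^2f)$ is $O(\log\LL)$ plus a short sum. In the model that sum is $\sum_pb(p)X(p^2)/p+O(1)$, which is bounded in $L^2$ by \eqref{eq:local}. This proves \eqref{eq:logone}.
\end{proof}

By Markov's inequality, $r\log\LL=o(\sqrt\LL)$ outside a set of probability $o(1)$, for both $\A_1$ and $\A_\phi$.

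\subsection{Proof of Theorem \ref{thm:nonvan}}

Take $g(u)=(\sin\pi\sigma u)^2/(\pi\sigma u)^2$, so that $g\ge0$, $g(0)=1$ and $\widehat g(0)=1/\sigma$. If $f\notin\G_\phi$, then by the even functional equation at least two zeros, counted with multiplicity, satisfy $|\gamma|\log T^4\le2\pi\kappa$. Since $g$ is decreasing on $[0,\kappa]$,
\begin{equation}\label{eq:detect}
1_{\G_\phi}\ \ge\ 1-\frac{D}{2g(\kappa)} .
\end{equation}
Proposition \ref{prop:density} with $q=1$ gives
\[
\liminf_{T\to\infty}\A_1(\G_\phi)\ \ge\ \vartheta\ :=\ 1-\frac1{2g(\kappa)}\Big(\frac1\sigma+\frac12\Big).
\]
As $\kappa\to0$ and $\sigma\to\frac34$, we have $\vartheta\to\frac1{12}$. This proves the first assertion, and the second follows from \eqref{eq:watson}. \qed

\subsection{Proof of Theorem \ref{thm:dist}}

By Lemma \ref{lem:gauss}, Proposition \ref{prop:transfer} and the method of moments, the law of $\mathbf P$ under $\A_1$ tends to $\gamma_m$. Let $D_i\ge0$ be the sum over zeros attached to $\phi_i$, with $g$ as above. By Proposition \ref{prop:density}, the image under $\mathbf P$ of the positive measure $D_i\,d\A_1$ tends to $(\frac1\sigma+\frac12)\gamma_m$. Hence \eqref{eq:detect} gives
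\begin{equation}\label{eq:joint}
\liminf_{T\to\infty}\A_1\big(\mathbf P\in\Omega,\ f\in\G_{\phi_i}\big)\ \ge\ \vartheta\,\gamma_m(\Omega)
\end{equation}
for every open $\Omega\subset\R^m$ whose boundary has measure zero.

Let $Z_{f,i}$ be defined like $Z_f$, with $\psi$ replaced by $c_i\phi_i$. By \eqref{eq:watson} and Lemma \ref{lem:log}, outside a set of probability $o(1)$ we have, for every $i$,
\begin{equation}\label{eq:compare}
Z_{f,i}\le\mathbf P_i+o(1),\qquad\text{and}\qquad Z_{f,i}=\mathbf P_i+o(1)\ \text{ if }f\in\G_{\phi_i}.
\end{equation}
The triangle inequality gives $Z_f\le\max_i\mathbf P_i+o(1)$, which proves \eqref{eq:upper}.

For \eqref{eq:lower}, fix $\eps>0$ and consider the disjoint sets
\[
\Omega_i=\{u\in\R^m:\ a+\eps<u_i<b-\eps,\quad u_j<u_i-\eps\ \text{ for all }j\ne i\}.
\]
Suppose that $\mathbf P\in\Omega_i$, that $f\in\G_{\phi_i}$, and that \eqref{eq:compare} holds. Then $|\xi_f(c_i\phi_i)|$ exceeds every other $|\xi_f(c_j\phi_j)|$ by a factor of at least $e^{\eps\sqrt\LL/4}$. So $Z_f=\mathbf P_i+o(1)$, which lies in $(a,b)$. Summing \eqref{eq:joint} over $i$,
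\[
\liminf_{T\to\infty}\A_1(a<Z_f<b)\ \ge\ \vartheta\sum_i\gamma_m(\Omega_i).
\]
As $\eps\to0$, the sum tends to $\gamma_m(a<\max_iu_i<b)=\Phi(b)^m-\Phi(a)^m$. Now let $\vartheta\to\frac1{12}$. \qed

\subsection{Proof of Corollary \ref{cor:noclt}}

We may pass to subsequences freely. Suppose first that $A_T|B_T|\to\infty$. Tightness then gives $\xi_f(\psi)/B_T\to1$ in probability. So $Z_f$ is within $o(1)$ of a number depending only on $T$, with probability tending to one. This contradicts \eqref{eq:lower} for one of the intervals $(0,1)$ and $(2,3)$. Hence $A_TB_T$ is bounded, and after translating the limit we may assume $B_T=0$.

Put $z_T=(\frac14\LL-\log A_T)/(\frac12\sqrt\LL)$, so that
\[
\log|A_T\xi_f(\psi)|=\tfrac12\sqrt\LL\,(Z_f-z_T).
\]
Tightness gives $\PP_T(Z_f>z_T+1)\to0$. By \eqref{eq:lower}, this forces $z_T\to\infty$. Then \eqref{eq:upper} gives $\PP_T(Z_f>z_T-1)\to0$, so $A_T\xi_f(\psi)\to0$ in probability. \qed

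\subsection{Proof of Theorem \ref{thm:weighted}}

By \eqref{eq:watson}, the smoothed weights in the theorem agree with those of $\A_\phi$, up to a constant and a factor $1+o(1)$. By Lemma \ref{lem:gauss} and Proposition \ref{prop:transfer}, the variable $(P_\phi-\LL)/\sqrt\LL$ is asymptotically standard Gaussian under $\A_\phi$. In view of \eqref{eq:watson} and \eqref{eq:logone}, it is enough to show that
\[
\log L(\tfrac12,\pf)\ =\ P_\phi-\tfrac12\LL+o(\sqrt\LL)\qquad\text{in $\A_\phi$-probability.}
\]

The upper bound is \eqref{eq:logup}. For the lower bound, fix $\eps>0$. Let $\mathcal B$ be the set of $f$ with
\[
P_\phi\le2\LL\qquad\text{and}\qquad L(\tfrac12,\pf)\le\exp\big(P_\phi-\tfrac12\LL-\eps\sqrt\LL\big).
\]
Since $\A_\phi(P_\phi>2\LL)\to0$, we need only show that $\A_\phi(\mathcal B)\to0$. Lemma \ref{lem:first} with $\ell=1$ gives
\begin{equation}\label{eq:B}
\A_\phi(\mathcal B)\ \ll\ e^{-\LL/2-\eps\sqrt\LL}\,\A_0\big(e^{P_\phi}1_{P_\phi\le2\LL}\big).
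\end{equation}

As in \cite{RS1}, we replace the exponential by $E_d(u)=\sum_{j\le d}u^j/j!$, here with $d=2\lceil10\LL\rceil$. This polynomial is positive, and $E_d(u)\ge e^u$ for $u\le0$. Moreover $|E_d(u)-e^u|\le2^{-d}e^{2|u|}$ for all real $u$. It follows that $e^u1_{u\le2\LL}\le2E_d(u)$.

The length of $E_d(P_\phi)$, and the sum of the absolute values of its coefficients, are at most $y^{O(d)}=T^{o(1)}$. So it is short. Proposition \ref{prop:transfer} and Lemma \ref{lem:gauss} now give
\[
\A_0\big(E_d(P_\phi)\big)\ \le\ \E_0e^{P_\phi}+2^{-d}\,\E_0e^{2|P_\phi|}+o(1)\ \ll\ e^{\LL/2}.
\]
By \eqref{eq:B}, $\A_\phi(\mathcal B)\ll e^{-\eps\sqrt\LL}$, as required. \qed

\section{Conclusion}\label{sec:concl}

Under GRH, a positive proportion of the fluctuations of an observable \eqref{eq:psi} are non-zero. They are spread over so many scales that no normalization gives a central limit theorem. The orthogonal symmetry of $\{\pf\}$ enters twice, each time through the average value $-1$ of $a(p^2)$. It produces the term $\frac12g(0)$ in the density of zeros, and hence the constant $\frac1{12}$. It also produces the drift $-\frac12\LL$ in \eqref{eq:logup}, which makes a typical fluctuation much smaller than its standard deviation.

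We have not proved the full Keating--Snaith prediction, in which \eqref{eq:lower} would hold with $1$ in place of $\frac1{12}$. That would require almost all the central values to be non-zero. We also do not treat observables with infinitely many Hecke components, or with a component in the continuous spectrum.

\appendix

\section{The Bessel transforms}\label{sec:app}

We prove Lemma \ref{lem:trace}. Put $z=4\pi\ell n/c$ and $B(u)=\int_0^\infty vh(v)\cos(2uv)\,dv$. The function $B$ is Schwartz.

For holomorphic forms of weight $k$, the Petersson formula \cite[Chapter 14]{IK} is
\[
\frac{2\pi^2}{k-1}\sum_f\frac{\lambda_f(\ell^2)\lambda_f(n^2)}{L(1,\sym^2f)}=\delta_{\ell,n}+2\pi i^k\sum_c\frac{S(\ell^2,n^2;c)}cJ_{k-1}(z).
\]
Multiply by $(k-1)h(\frac{k-1}{2T})/(2\pi^2T^2)$ and sum over even $k$. By Poisson summation, the coefficient of $\delta_{\ell,n}$ is $I(h)+O(T^{-A})$. The integral
\[
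-\frac1{2\pi}\int_{-\pi}^\pi\sin(z\cos u)e^{-i(k-1)u}\,du
\]
equals $i^kJ_{k-1}(z)$ for even $k$ and vanishes for odd $k$. Applying Poisson summation again, the coefficient of $S(\ell^2,n^2;c)/c$ is a constant multiple of
\begin{equation}\label{eq:holker}
\int_\R\sin(z\cos u)B(Tu)\,du .
\end{equation}
The terms with $c>T^{100}$ are negligible, by Weil's bound and $J_{k-1}(z)\ll z$.

For Maass forms, let $F$ be even, entire, and rapidly decaying in horizontal strips. The Kuznetsov formula \cite[Chapter 16]{IK} is
\begin{multline*}
2\sum_f\frac{F(t_f)\lambda_f(\ell^2)\lambda_f(n^2)}{L(1,\sym^2f)}+\frac1\pi\int_\R\frac{F(t)\tau_t(\ell^2)\tau_t(n^2)}{|\zeta(1+2it)|^2}\,dt\\
=\frac{\delta_{\ell,n}}{\pi^2}\int_\R F(t)\,t\tanh\pi t\,dt+\sum_c\frac{S(\ell^2,n^2;c)}c\,\frac{2i}\pi\int_\R J_{2it}(z)\frac{F(t)\,t}{\cosh\pi t}\,dt .
\end{multline*}
Take for $F$ the convolution of $h(|t|/T)$ with a fixed even function whose Fourier transform is smooth, compactly supported and equal to $1$ near $0$. On the real line, $F(t)=h(|t|/T)+O((T+|t|)^{-A})$.

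Moving the last integral to $\operatorname{Im}t=-\frac38$ bounds it by $O(T^2z^{3/4})$ when $z\le1$. By Weil's bound, the terms with $c>T^{100}$ are then $O(T^{-10})$ in total. Everywhere else we may replace $F(t)$ by $h(|t|/T)$, and $\tanh\pi t$ by $\operatorname{sgn}t$. We use the classical Fourier transform (also used in \cite[\S2]{SZ})
\[
\frac{J_{2it}(z)-J_{-2it}(z)}{\sinh\pi t}=-\frac{2i}\pi\int_\R\cos(z\cosh u)\cos(2tu)\,du .
\]
After division by $2T^2$, we obtain the first two terms of \eqref{eq:trace}. Up to $O(T^{-A})$, the coefficient of $S(\ell^2,n^2;c)/c$ is a constant multiple of
\begin{equation}\label{eq:maassker}
\int_\R\cos(z\cosh u)B(Tu)\,du .
\end{equation}

In \eqref{eq:holker} and \eqref{eq:maassker}, replace $\cos u$ and $\cosh u$ by $1\mp u^2/2$. The error is $O(zT^{-5}+T^{-A})$. Summed over $c\le T^{100}$ with $|S(\ell^2,n^2;c)|\le c$, this gives the error term of \eqref{eq:trace}. Finally, the Fresnel integral gives
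\[
\int_\R e^{\pm izu^2/2}B(Tu)\,du=e^{\pm\pi i/4}\sqrt{\frac{2\pi}z}\int_0^\infty vh(v)e^{\mp2iv^2T^2/z}\,dv .
\]
The last integral is a Schwartz function of $T^2/z$, and $e^{\pm iz}=e(\pm2\ell n/c)$. Restoring the negligible terms with $c>T^{100}$ yields \eqref{eq:trace}. Each step is linear in $h$ and uses finitely many of its derivatives, which gives the stated uniformity. \qed

\end{document}
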